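\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,tikz-cd}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{subsection}
\newtheorem{propn}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
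\newcommand{\TT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mh}{\widehat{\mathcal{M}}}
\newcommand{\Mfr}{\mathcal{M}^{\mathrm{fr}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Surf}{\mathrm{Surf}}
\newcommand{\Bord}{\mathrm{Bord}^{+}}
\newcommand{\icat}{$\infty$-category}
\DeclareMathOperator{\Algd}{Algd}
\DeclareMathOperator{\Pair}{Pair}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator*{\colim}{colim}

\title{Deligne--Mumford Spaces by Change of Labels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We prove Kontsevich's conjecture on trivializing the circle action in
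  its modular form: the Deligne--Mumford modular $\infty$-operad is
  obtained from that of surfaces by collapsing its space of labels
  $BS^{1}$ to a point. We show that changing the trivialization acts by
  Givental's formula in all genera. We then prove that a smooth and
  proper Calabi--Yau algebra with a splitting of its Hodge filtration
  determines a cohomological field theory, as predicted by Kontsevich
  and Soibelman.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Families of two-dimensional field theories are usually described in one
of two ways. In a \emph{topological conformal field theory} the
operations are parametrized by the moduli spaces $\Mfr_{g,n}$ of
surfaces with parametrized boundary, while in a \emph{cohomological
field theory} \cite{KM} they are parametrized by the Deligne--Mumford
stacks $\Mb_{g,n}$. In the first case the annuli make the circle group
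$\TT$ act on the state space. Kontsevich conjectured that this is the
only difference: a theory of the second kind should be the same as one of
the first kind together with a homotopy trivialization of the circle
action (see \cite{Cos09,DC}). The motivation comes from mirror symmetry.
The Hochschild complex of a Calabi--Yau $A_{\infty}$-algebra has
operations for all surfaces with at least one input \cite{Cos07,KS}, and
Kontsevich and Soibelman \cite[\S 11]{KS} predicted that for a smooth
algebra a splitting of the Hodge filtration should extend these to a
cohomological field theory.

In genus zero the conjecture was proved for operads by Drummond-Cole
\cite{DC}, and at the chain level by Khoroshkin, Markarian, and Shadrin
\cite{KMS}; the relation to the Givental group in genus zero is
established in \cite{KMS,DSV}. In higher genus, Oancea and Vaintrob
\cite{OV} treated operads, where only tree-like curves appear. The
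closest result to ours is due to Deshmukh \cite{Des}, who obtained the
Deligne--Mumford \emph{properad} by compatibly trivializing several
families of annuli; under a positive boundary condition he gets a partial
compactification instead. Cohomological field theories are, however,
algebras for a \emph{modular} operad \cite{GK}, which has no division
into inputs and outputs and includes curves without marked points. In
this setting the best result we know of is that of Tu \cite{Tu}, who
recovered the rational homology of $\Mb$ from $\Mfr$ by a sum over
graphs. Our goal is to prove the conjecture for modular operads at the
level of spaces, and to deduce the prediction for Calabi--Yau algebras.

Our method comes from the approach to enrichment of Chu and Haugseng
\cite{CH}. They separate a structure such as a modular operad into a
space $X$ of labels and an \emph{algebroid}, which is an algebra for an
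\icat{} of $X$-labelled graphs, and they let $X$ vary. We use this to
take the circle action out of the operations and put it into the labels.
Surfaces then form an algebroid $\Surf$ over $B\TT$, and trivializing the
circle action means applying the left adjoint $p_{!}$ of relabelling
along $p \colon B\TT \to *$. Unlike a general homotopy pushout of
operads, this is computed by a single left Kan extension.

In \S\ref{sec:general} we set up labelled stable graphs and describe
$p_{!}$ as a colimit over graphs with edges of two colours
(Theorem~\ref{thm:formula}). In \S\ref{sec:surf} we apply this to
surfaces, and prove the following:
\begin{itemize}
\item There is an equivalence $p_{!}\Surf \simeq \Mb$ of modular
  $\infty$-operads, for all stable $(g,n)$ including $n=0$
  (Theorem~\ref{thm:main}). Hence Kontsevich's conjecture holds for
  theories valued in any presentably symmetric monoidal \icat{}, such as
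  chain complexes over $\mathbb{Z}$ or spectra (Corollary~\ref{cor:th}).
\item In characteristic zero, a change of trivialization acts on
  cohomology classes by Givental's sum over graphs, in every genus
  (Theorem~\ref{thm:giv}).
\item A theory defined only for surfaces with at least one input gives a
  modular theory as soon as its product has a homotopy unit
  (Theorem~\ref{thm:pos}). The cobordism hypothesis is not used here.
\item A smooth finite-dimensional cyclic $A_{\infty}$-algebra with a
  compatible splitting determines a cohomological field theory on its
  Hochschild homology, which extends the operations of \cite{Cos07,KS}
  (Theorem~\ref{thm:cy}).
\end{itemize}
Our cohomological field theories are not required to have a flat unit. We
do not compare their correlators with the invariants of \cite{Cos09,CCT},
nor with geometric Gromov--Witten invariants.

Several other ideas are borrowed. Assembling the homotopy type of
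$\Mb_{g,n}$ from its strata goes back to Charney and Lee \cite{CL} (see
also \cite{EG}), and the real blow-ups we use are those of \cite{KSV}.
Bordisms are treated as an $\infty$-properad with a space of colours in
\cite{BS}. Detecting classes on strata by means of Euler classes is the
Atiyah--Bott argument, which was applied to field theories by Teleman
\cite{Tel}. The use of units and Ran spaces in \S\ref{subsec:pos} follows
Lurie \cite[\S\S 5.4--5.5]{HA}.

\section{General theory}\label{sec:general}

Throughout, $\cS$ is the \icat{} of spaces and $\cC$ is a presentably
symmetric monoidal \icat{} with unit $\one$. We identify an \icat{} with
its nerve $N_{\bullet}$, which is a complete Segal space.

\subsection{Review of stable graphs}
In this section we recall Costello's description \cite{Cos04} of the
modular operads of \cite{GK}.

\begin{defn}
  An \emph{aggregate} $A$ consists of a finite set $V(A)$ of vertices, a
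  finite set $H(A)$ of flags, a map $H(A) \to V(A)$, and a genus
  $g(v) \geq 0$ for each vertex. We require $2g(v)-2+n(v)>0$, where
  $n(v)$ is the number of flags at $v$. A \emph{corolla} is an aggregate
  with one vertex. A morphism $\phi \colon A \to B$ consists of
  \begin{itemize}
  \item an injection $H(B) \to H(A)$,
  \item a partition of its complement into two-element sets, called
    \emph{edges},
  \item a map $V(A) \to V(B)$ that is compatible with the injection and
    takes the two ends of each edge to the same vertex.
  \end{itemize}
  The graph lying over each $w \in V(B)$ must be non-empty and connected,
  with $b_{1}+\sum g(v) = g(w)$. We write $E(\phi)$ for the set of edges.
  Aggregates form a symmetric monoidal category $\bG$ under disjoint
  union.
\end{defn}

\begin{observation}\label{obs:graphs}
  If $c$ is a corolla of type $(g,n)$, then $\bG_{/c}$ is the category of
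  stable graphs of type $(g,n)$ and edge contractions. We write a stable
  graph as $\Gamma \colon A_{\Gamma} \to c$. The following properties are
  immediate from the definition:
  \begin{enumerate}[(i)]
  \item Every morphism in $\bG$ is an epimorphism.
  \item The category of factorizations of a morphism $\phi$ is equivalent
    to the poset of subsets of $E(\phi)$.
  \item $\bG_{/A} \times \bG_{/A'} \simeq \bG_{/A \sqcup A'}$ and
    $\bG_{/\emptyset} \simeq *$.
  \end{enumerate}
\end{observation}

\begin{notation}
  Let $\bB$ be the category of finite sets in which a morphism $H \to H'$
  is an injection $H' \to H$ with a partition of the complement into
  two-element sets. Forgetting vertices is a symmetric monoidal functor
  $\bG \to \bB$.
\end{notation}

\subsection{Labelled graphs and algebroids}
We now label flags by the points of a space $X$ with an action of
$C_{2} = \{1,\sigma\}$. As in \cite{CH}, a labelling of an edge $e$ is an
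equivariant map $e \to X$. Labelled edges thus form the space
$X_{hC_{2}}$.

\begin{construction}
  Let $\Sym$ denote the free commutative monoid functor. Taking a
  labelled edge to its two labelled flags gives a map
  $\partial \colon X_{hC_{2}} \to \Sym(X)$. We define a simplicial
  commutative monoid in $\cS$ as the pushout
  \[ N_{\bullet}\bB_{X} := \Sym(X)
    \amalg_{\Sym(X_{hC_{2}} \times \partial\Delta^{1})}
    \Sym(X_{hC_{2}} \times \Delta^{1}), \]
  where the vertex $0$ is attached by $\partial$ and the vertex $1$ by
  the constant map at $\emptyset$.
\end{construction}

\begin{defn}
  Let $\Pair_{X}(\cC)$ be the space of pairs $(V,b)$, where
  $V \colon X \to \cC$ is a functor and
  $b \colon V(x) \otimes V(\sigma x) \to \one$ is a natural
  transformation of functors on $X_{hC_{2}}$. For $X = *$ this is an
  object with a symmetric pairing.
\end{defn}

\begin{propn}\label{propn:brauer}
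  $N_{\bullet}\bB_{X}$ is the nerve of a symmetric monoidal \icat{}
  $\bB_{X}$, and $\bB_{*} \simeq \bB$. The space of symmetric monoidal
  functors $\bB_{X} \to \cC$ is $\Pair_{X}(\cC)$.
\end{propn}
\begin{proof}
  There are $k$ non-constant $k$-simplices in $\Delta^{1}$, so
  \[ N_{k}\bB_{X} \simeq \Sym(X) \times \Sym(X_{hC_{2}})^{k}. \]
  The $i$th vertex of $(H,m_{1},\ldots,m_{k})$ is
  $H \sqcup \partial m_{i+1} \sqcup \cdots \sqcup \partial m_{k}$. The
  target map $N_{1} \to N_{0}$ is therefore a product projection, and the
  Segal condition follows. An invertible morphism preserves the number of
  flags, so it has no edges and is degenerate; this is completeness. For
  $X=*$ the formula gives the nerve of $\bB$. Finally, the nerve is fully
  faithful and preserves products, so symmetric monoidal functors are the
  same as maps of simplicial commutative monoids. The last claim is then
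  the universal property of the pushout.
\end{proof}

\begin{defn}
  Let $\bG_{X} := \bG \times_{\bB} \bB_{X}$. A \emph{modular algebroid}
  over $X$ in $\cC$ is a symmetric monoidal functor $\bG_{X} \to \cC$; we
  write $\Algd_{X}(\cC)$ for the \icat{} of these. For $X = *$ we call
  them \emph{modular $\infty$-operads}. A map $f \colon X \to Y$ of
  $C_{2}$-spaces gives a relabelling functor $f^{*}$ by restriction, and
  we let $\Algd(\cC) \to \Fun(BC_{2},\cS)$ be the associated cartesian
  fibration.
\end{defn}

\begin{remark}
  This adapts the algebroids of \cite{CH} to stable graphs, which have no
  identity operations, and uses disjoint unions in place of inert
  morphisms. We will prove what we need about this version directly.
\end{remark}

\begin{example}\label{ex:BT}
  Let $X = B\TT$, with $\sigma$ induced by inversion, so that
  $X_{hC_{2}} \simeq BO(2)$. An algebroid over $X$ has an action of
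  $\TT \wr \Sigma_{n}$ on its object of $(g,n)$-ary operations. Gluing
  two flags is coherently invariant under rotating them by opposite
  angles. The algebroids obtained by relabelling along $B\TT \to *$ are
  modular $\infty$-operads with trivial circle actions.
\end{example}

\begin{defn}
  For $(V,b) \in \Pair_{X}(\cC)$, let $\End_{V,b}$ be the algebroid
  $\bG_{X} \to \bB_{X} \to \cC$. For $O \in \Algd_{X}(\cS)$, the space of
  \emph{$O$-theories} on $(V,b)$ is
  \[ \Th(O;V,b) := \Map_{\Algd_{X}(\cC)}(\one \otimes O, \End_{V,b}). \]
  Thus a theory assigns to each $n$-ary operation a map from $\one$ to an
  $n$-fold tensor product of values of $V$, and it takes gluing to
  contraction with $b$.
\end{defn}

\begin{notation}
  An algebroid $O \in \Algd_{X}(\cS)$ corresponds to a symmetric monoidal
  left fibration $\cE(O) \to \bG_{X}$. For a morphism
  $\phi \colon A \to B$ in $\bG$, we write $O[A]$ and $O[\phi]$ for the
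  spaces of objects and morphisms of $\cE(O)$ over $A$ and $\phi$. Then
  \[ O[\phi] \simeq O[A] \times_{X^{H(A)}} X(\phi), \qquad
    X(\phi) := X^{H(B)} \times \prod_{e \in E(\phi)} \Map_{C_{2}}(e,X). \]
\end{notation}

\begin{observation}\label{obs:lifts}
  By the proof of Proposition~\ref{propn:brauer}, the space of lifts to
  $\bG_{X}$ of a chain $A_{0} \to \cdots \to A_{k}$ with composite $\phi$
  is $X(\phi)$. Since $\cE(O) \to \bG_{X}$ is a left fibration, the space
  of lifts to $\cE(O)$ is $O[\phi]$. In other words, lifting a chain is
  the same as lifting its composite.
\end{observation}

Our examples will be built from families over simplices. For this we use
that geometric realization preserves a pullback of simplicial spaces if
$\pi_{0}$ of the base is a constant simplicial set (apply
\cite[Lemma 5.5.6.17]{HA} to each component).

\begin{lemma}\label{lem:realize}
  Let $(X_{\bullet},O_{\bullet})$ be a simplicial object of $\Algd(\cS)$
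  with each $X_{k}$ connected. Then there is an algebroid $O$ over
  $X := |X_{\bullet}|$ with
  $N_{m}\cE(O) \simeq |N_{m}\cE(O_{\bullet})|$, natural in
  $(X_{\bullet},O_{\bullet})$.
\end{lemma}
\begin{proof}
  Realization preserves finite products, so
  $|N_{m}\bG_{X_{\bullet}}| \simeq N_{m}\bG_{X}$ by
  Observation~\ref{obs:lifts}. The left fibration condition says that
  $N_{m}\cE(O_{k})$ is a pullback over $N_{0}\bG_{X_{k}}$, whose set of
  components does not depend on $k$. It is therefore preserved by
  realization. So are the commutative monoid structures, and the
  equivalences $O_{k}[A \sqcup A'] \simeq O_{k}[A] \times O_{k}[A']$ and
  $O_{k}[\emptyset] \simeq *$.
\end{proof}

\subsection{Change of labels}
In this section we describe the left adjoint to relabelling along
$p \colon X \to *$.

\begin{propn}\label{propn:lke}
  The functor $p^{*}$ has a left adjoint
  $p_{!} \colon \Algd_{X}(\cC) \to \Algd_{*}(\cC)$, given by left Kan
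  extension along $\bG_{X} \to \bG$. It commutes with
  $\one \otimes (-) \colon \cS \to \cC$.
\end{propn}
\begin{proof}
  Left Kan extension along a symmetric monoidal functor is symmetric
  monoidal for Day convolution. It therefore gives the left adjoint to
  restriction on commutative algebras, that is, on lax symmetric monoidal
  functors \cite[\S\S 2.2.6, 4.8.1]{HA}. By
  Observations~\ref{obs:graphs}(iii) and~\ref{obs:lifts} we have
  \[ (\bG_{X})_{/A} \times (\bG_{X})_{/A'} \simeq
    (\bG_{X})_{/A \sqcup A'}, \qquad (\bG_{X})_{/\emptyset} \simeq *. \]
  As the tensor product preserves colimits in each variable, the
  pointwise formula shows that the Kan extension of a symmetric monoidal
  functor is symmetric monoidal. The same formula gives the last claim.
\end{proof}

\begin{observation}\label{obs:pushout}
  Let $\emptyset_{X}$ be the initial object of $\Algd_{X}(\cS)$. A map
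  out of $(X,\emptyset_{X})$ in $\Algd(\cS)$ is just a map of label
  spaces. Hence $(*,p_{!}O)$ is the pushout of
  \[ (X,O) \leftarrow (X,\emptyset_{X}) \to (*,\emptyset_{*}). \]
  For $X = B\TT$ it is thus the homotopy quotient of $O$ by the circle.
\end{observation}

\begin{defn}
  For an \icat{} $\cK$, let $\Tw(\cK)$ be the twisted arrow \icat{} whose
  $k$-simplices are the chains
  $K_{0} \to \cdots \to K_{k} \to K'_{k} \to \cdots \to K'_{0}$, with
  $i$th vertex $K_{i} \to K'_{i}$. For an aggregate $A$ we put
  $\bI_{A} := \Tw(\bG_{/A})$. We view an object $B \to B' \to A$ as a
  \emph{two-coloured graph}: the edges of $B \to B'$ are \emph{black} and
  those of $B' \to A$ are \emph{white}. Up to isomorphism, a morphism
  contracts some black edges and turns some others white.
\end{defn}

\begin{theorem}\label{thm:formula}
  For $O \in \Algd_{X}(\cS)$ there is a natural equivalence
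  \[ p_{!}O(A) \simeq \colim_{(B \to B' \to A) \in \bI_{A}} O[B \to B']. \]
\end{theorem}
\begin{proof}
  By Proposition~\ref{propn:lke}, $p_{!}O(A)$ is the classifying space of
  $\cK := \cE(O) \times_{\bG} \bG_{/A}$. The nerve of $\Tw(\cK)$ is the
  edgewise subdivision of that of $\cK$, so it has the same realization.
  The composite of a chain $K_{0} \to \cdots \to K'_{0}$ is the initial
  vertex of the corresponding simplex of $\Tw(\cK)$. So
  Observation~\ref{obs:lifts} says that $\Tw(\cK) \to \bI_{A}$ is a left
  fibration with fibres $O[B \to B']$, and its classifying space is the
  stated colimit.
\end{proof}

\subsection{Gysin maps}\label{subsec:gysin}
In this section $X = B\TT$ and $O \in \Algd_{X}(\cS)$. We will see that
the cohomology of $p_{!}O$ behaves like that of a manifold with a normal
crossings divisor. We fix a field $\Bbbk$ of characteristic zero and
write $H^{*}(Y) := \prod_{j} H^{j}(Y;\Bbbk)$.

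\begin{notation}
  The labels of the flags of $A$ give a map $p_{!}O(A) \to X^{H(A)}$, and
  so line bundles $L_{h}$ with Chern classes $x_{h}$. For a stable graph
  $\Gamma$, the bundle
  \[ \nu_{\Gamma} := \bigoplus_{\{h,h'\} \in E(\Gamma)} L_{h} \otimes L_{h'} \]
  on $p_{!}O(A_{\Gamma})$ has Euler class
  $e_{\Gamma} = \prod (x_{h}+x_{h'})$. For a map $m \colon G \to \Gamma$
  of stable graphs, we write $m^{*}$ for restriction along
  $O[A_{G}] \to p_{!}O(A_{G}) \to p_{!}O(A_{\Gamma})$. For
  $y \in H^{*}(p_{!}O(c))$ we write $y|_{G}$ for its restriction to
  $O[A_{G}]$, which is the term of the colimit where all edges of $G$ are
  white.
\end{notation}

\begin{construction}\label{con:gysin}
  Fix a stable graph $\Gamma \colon A_{\Gamma} \to c$. A \emph{marking}
  of a two-coloured graph $B \to B' \to c$ is a map $B \to A_{\Gamma}$
  over $c$. It identifies $E(\Gamma)$ with a set of edges of the graph,
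  and we call it \emph{white} if all of these are white. Markings pull
  back along morphisms of $\bI_{c}$, and marked graphs form a category
  \[ \bI^{\Gamma} \simeq \bI_{A_{\Gamma}} \times
    (\mathrm{black} \to \mathrm{white})^{E(\Gamma)}. \]
  Let $\partial\bI^{\Gamma}$ be the full subcategory where the marking is
  not white. For an edge $e = \{h,h'\}$, the map
  $\Map_{C_{2}}(e,X) \to X \times X$ is the circle bundle of
  $L_{h} \otimes L_{h'}$. Since colimits of spaces are universal, the
  colimits of $O[-]$ over $\bI^{\Gamma}$ and $\partial\bI^{\Gamma}$ are
  the disc and sphere bundles of $\nu_{\Gamma}$ over
  $p_{!}O(A_{\Gamma})$.

  The chains on $p_{!}O(c)$ are the realization of the simplicial object
  \[ [k] \mapsto \bigoplus_{G_{0} \to \cdots \to G_{k}} C_{*}(O[G_{0}]), \]
  where the sum is over chains in $\bI_{c}$. The relative chains of the
  disc and sphere bundles have the same description, with the sum taken
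  over chains together with a white marking of $G_{k}$. There the last
  face map is zero on a summand unless the induced marking of $G_{k-1}$
  is white. Summing over all white markings defines a map $t_{\Gamma}$
  from the first object to the second. It clearly commutes with all the
  structure maps except perhaps the last face. It commutes with that too,
  since white edges are never contracted and stay white, so that each
  white marking of $G_{k-1}$ is induced by a unique white marking of
  $G_{k}$. Composing the Thom isomorphism with $t_{\Gamma}^{*}$ gives a
  map
  \[ \gamma_{\Gamma} \colon H^{*}(p_{!}O(A_{\Gamma})) \to H^{*}(p_{!}O(c)) \]
  of degree $2|E(\Gamma)|$, natural in $O$.
\end{construction}

\begin{propn}\label{propn:gysin}\
  \begin{enumerate}[(i)]
  \item We have
    $\gamma_{\Gamma}(\alpha)|_{G} = \sum_{m \colon G \to \Gamma} m^{*}(e_{\Gamma}\alpha)$.
  \item If $O = p^{*}P$ for a modular $\infty$-operad $P$, then a class
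    $y \in H^{*}(p_{!}O(c))$ with $y|_{G} = 0$ for all $G$ is zero.
  \end{enumerate}
\end{propn}
\begin{proof}
  Part (i) is the definition of $t_{\Gamma}$ on $0$-simplices, since the
  Thom class restricts to the Euler class.

  For (ii), let $F_{r}$ be the subcomplex of chains where $G_{k}$ has at
  most $r$ white edges. This is a finite filtration. If $G_{k}$ has
  exactly $r$ white edges, then contracting its black edges gives a graph
  $\Gamma$ with $r$ edges, and its white markings by $\Gamma$ form an
  $\Aut(\Gamma)$-torsor. Hence $F_{r}/F_{r-1}$ is the sum over such
  $\Gamma$ of the $\Aut(\Gamma)$-coinvariants of the relative chains for
  the subcategory of $\bI^{\Gamma}$ where all unmarked edges are black.
  This subcategory is
  $\bG_{/A_{\Gamma}} \times (\mathrm{black} \to \mathrm{white})^{E(\Gamma)}$,
  and its first factor has a terminal object. By the Thom isomorphism,
  the cohomology of $F_{r}/F_{r-1}$ is therefore a shift of
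  $\bigoplus_{\Gamma} H^{*}(O[A_{\Gamma}])^{\Aut(\Gamma)}$, and
  restriction to $O[A_{\Gamma}]$ is multiplication by $e_{\Gamma}$ on the
  summand for $\Gamma$.

  Now $O[A_{\Gamma}] \simeq X^{H(A_{\Gamma})} \times P(A_{\Gamma})$, so
  its cohomology is a power series ring in the $x_{h}$ and multiplication
  by $e_{\Gamma}$ is injective. If $y$ vanishes on $F_{r-1}$, then its
  restriction to $F_{r}$ comes from a class on $F_{r}/F_{r-1}$. That
  class is killed by the $e_{\Gamma}$ and so is zero. We conclude by
  induction on $r$.
\end{proof}

\section{Surfaces and field theories}\label{sec:surf}

From now on $X = B\TT$, as in Example~\ref{ex:BT}.

\subsection{The algebroid of surfaces}\label{subsec:surfaces}
In this section we define the three algebroids we want to compare. The
homotopy type of a topological stack $F$ is the realization of the
simplicial groupoid $F(\Delta^{\bullet})$. Bundles over simplices are
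trivial, so for a quotient stack $[Y/K]$ this is $Y_{hK}$. In particular
$X \simeq |X_{\bullet}|$, where $X_{k}$ is the connected groupoid of
principal $\TT$-bundles over $\Delta^{k}$. An edge labelled in $X_{k}$ is
a pair of bundles with an \emph{anti-isomorphism} between them, meaning a
homeomorphism over $\Delta^{k}$ that inverts the action.

\begin{construction}
  By a \emph{surface} we mean a compact oriented topological surface
  whose boundary circles have the structure of $\TT$-torsors, with $\TT$
  rotating against the boundary orientation. It is \emph{stable} if all
  components have negative Euler characteristic; its components and
  boundary circles then form an aggregate. Bundles of stable surfaces
  over $\Delta^{k}$ can be glued along anti-isomorphisms of boundary
  circles, and so form an algebroid in groupoids over $X_{k}$.
  Lemma~\ref{lem:realize} gives $\Surf \in \Algd_{X}(\cS)$. Its value at
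  a labelled corolla is
  $B\mathrm{Homeo}^{+}_{\partial}(\Sigma_{g,n}) \simeq \Mfr_{g,n}$.
\end{construction}

\begin{construction}
  The stacks $\Mb(A) := \prod_{v} \Mb_{g(v),n(v)}$ and their clutching
  maps similarly give $\Mb \in \Algd_{*}(\cS)$. A \emph{phase} at a node
  of a curve is a ray in the tensor product of the two tangent lines.
  Equivalently, it is an anti-isomorphism between the two circles of
  tangent rays. Let $\Mh_{g,n}$ be the stack of stable curves with a
  phase at each node \cite{KSV}. We label each marked point by its circle
  of tangent rays, so that $x_{h} = -\psi_{h}$. Gluing along a labelled
  edge then produces a node with a phase, and Lemma~\ref{lem:realize}
  gives $\Mh \in \Algd_{X}(\cS)$. Forgetting phases is a map
  $\Mh \to p^{*}\Mb$.
\end{construction}

We use the following classical facts, for which see \cite[Chapters X--XII
and XV]{ACG}, \cite{KSV}, and \cite{Ham}:
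\begin{enumerate}[(F1)]
\item $\Mb(A)$ is a quotient $[Y/K]$ of a complex manifold by a complex
  Lie group. The clutching maps
  $\xi_{\Gamma} \colon \Mb(A_{\Gamma}) \to \Mb(A)$ are representable
  finite immersions, and the normal line for an edge is the tensor
  product of the two tangent lines.
\item Let $Y \to \Mb(A)$ be a holomorphic submersion from a manifold, and
  let $G$ be the dual graph of the curve at $y \in Y$. Then $y$ is the
  centre of arbitrarily small polydiscs $U = D^{E(G)} \times D^{q}$ in
  which the node $e$ persists exactly where the coordinate $t_{e}$
  vanishes. The pullback of $\xi_{\Gamma}$ to $U$ is the disjoint union,
  over all $m \colon G \to \Gamma$, of the loci where $t_{e} = 0$ for the
  edges that $m$ does not contract.
\item $\Mh_{g,n}$ is the real oriented blow-up of $\Mb_{g,n}$ along the
  branches of the boundary. Over $U$ it is
  $\widetilde{D}^{E(G)} \times D^{q}$, where
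  $\widetilde{D} = [0,1) \times S^{1}$.
\item Replace the marked points and the branches at the nodes of a curve
  by their circles of tangent rays, and glue using the phases. This gives
  a bundle of surfaces over $\Mh_{g,n}$. Its classifying map is an
  equivalence on homotopy types, both sides being classifying spaces for
  the mapping class group.
\end{enumerate}

\begin{observation}
  The construction in (F4) preserves labels and commutes with gluing. It
  therefore defines an equivalence $\Mh \simeq \Surf$ in
  $\Algd_{X}(\cS)$, and so we get a map $\Surf \to p^{*}\Mb$.
\end{observation}

\subsection{Trivializing the circle action}
We can now prove Kontsevich's conjecture:

\begin{theorem}\label{thm:main}
  The adjoint map $p_{!}\Surf \to \Mb$ is an equivalence of modular
  $\infty$-operads.
\end{theorem}

For a two-coloured graph $B \to B' \to A$, the space $\Mh[B \to B']$ is
the homotopy type of a stack. Its points are curves for the vertices of
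$B$, with phases at all their nodes and at the black edges. Clutching
along all edges gives a representable map from this stack to $\Mb(A)$.
For $Y \to \Mb(A)$ we write $Y[B \to B']$ for the pullback. If $Y$ is a
space, these form a diagram of topological spaces over $Y$ indexed by
$\bI_{A}$.

\begin{lemma}\label{lem:local}
  If $Y \to \Mb(A)$ is a holomorphic submersion from a manifold, then the
  map $\operatorname{hocolim}_{\bI_{A}} Y[-] \to Y$ is a weak
  equivalence.
\end{lemma}
\begin{proof}
  In the Bousfield--Kan model, the preimage of an open set $U$ is the
  homotopy colimit of $U[-]$. A map that is a weak equivalence over each
  member of a basis is a weak equivalence \cite[Theorem 6]{McC}. So we
  may assume that $Y$ is a polydisc $U$ as in (F2), with dual graph $G$
  at its centre.

  By (F2), $U[B \to B']$ is a disjoint union indexed by the maps
  $A_{G} \to B$ over $A$. The homotopy colimit can therefore be computed
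  over the category of elements of this indexing functor, whose objects
  are the factorizations $A_{G} \to B \to B' \to A$. By
  Observation~\ref{obs:graphs}(ii) this category is equivalent to the
  poset
  \[ (\mathrm{contracted} \leftarrow \mathrm{black} \to
    \mathrm{white})^{E(G)}. \]
  If $e$ is contracted, then $t_{e}$ is arbitrary and there is a phase
  when it vanishes. If $e$ is black, then $t_{e} = 0$ and there is a
  phase. If $e$ is white, then $t_{e} = 0$ and there is no phase. By (F3)
  the diagram is thus the product of $D^{q}$ with one copy of
  \[ \widetilde{D} \hookleftarrow S^{1} \to \{0\} \]
  for each edge of $G$. The first map is a homotopy equivalence, so the
  homotopy pushout is contractible. Hence the whole homotopy colimit is
  contractible, as is $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  We may replace $\Surf$ by $\Mh$. Write $\Mb(A) = [Y/K]$ as in (F1). By
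  Theorem~\ref{thm:formula}, the map $p_{!}\Mh(A) \to \Mb(A)$ is
  \[ \colim_{\bI_{A}} Y[-]_{hK} \to Y_{hK}. \]
  Homotopy orbits commute with colimits, so this is an equivalence by
  Lemma~\ref{lem:local}.
\end{proof}

\begin{cor}\label{cor:th}
  For every modular $\infty$-operad $P$ in $\cC$, restriction gives an
  equivalence
  $\Map(\one \otimes \Mb, P) \simeq \Map(\one \otimes \Surf, p^{*}P)$. In
  particular, if $\Th(-;\cC)$ denotes the space of theories on all
  $(V,b)$, then we have a pullback square
  \[
    \begin{tikzcd}
      \Th(\Mb;\cC) \arrow{r} \arrow{d} & \Th(\Surf;\cC) \arrow{d} \\
      \Pair_{*}(\cC) \arrow{r}{p^{*}} & \Pair_{B\TT}(\cC).
    \end{tikzcd}
  \]
\end{cor}
\begin{proof}
  Combine Theorem~\ref{thm:main} with Proposition~\ref{propn:lke}. Taking
  $P = \End_{V,b}$ shows that the square gives equivalences on vertical
  fibres.
\end{proof}

\subsection{The Givental action}
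By Corollary~\ref{cor:th}, the automorphism group of $p^{*}(V,b)$ acts on
\[ \Th(\Mb;V,b) \simeq \Th(\Surf;p^{*}(V,b)), \]
for any $\cC$. In this section we identify this action in characteristic
zero.

\begin{notation}
  Let $\Lambda := \Bbbk[\beta^{\pm 1}]$ with $\beta$ of degree $2$, so
  that $\Mod_{\Lambda}$ is the \icat{} of $\mathbb{Z}/2$-graded
  complexes. Let $W$ be a finite-dimensional $\mathbb{Z}/2$-graded vector
  space with an even symmetric pairing $b$. A theory
  $\Omega \in \Th(\Mb;W,b)$ has underlying even classes
  $\Omega_{g,n} \in H^{*}(\Mb_{g,n}) \otimes W^{\otimes n}$. These are
  $\Sigma_{n}$-invariant and satisfy
  \begin{equation}\label{eq:glue}
    \xi_{\Gamma}^{*}\Omega_{g,n} = \Big(\prod_{e \in E(\Gamma)} b_{e}\Big)
    \bigotimes_{v} \Omega_{v},
  \end{equation}
  where $b_{e}$ contracts the two factors that belong to $e$. If $b$ is
  non-degenerate, these are the axioms of a cohomological field theory.

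  An automorphism $R$ of $p^{*}(W,b)$ has an underlying even series
  $R(x) \in \End(W)[[x]]$ with $b \circ (R(x) \otimes R(-x)) = b$. We can
  therefore define a series of bilinear forms by
  \[ \Delta(x,x') := \frac{b \circ (R(x) \otimes R(x')) - b}{x+x'}. \]
\end{notation}

\begin{theorem}\label{thm:giv}
  The classes underlying $R \cdot \Omega$ are
  \[ (R \cdot \Omega)_{g,n} = \sum_{\Gamma} \frac{1}{|\Aut \Gamma|}\,
    \xi_{\Gamma,*}\Big( \prod_{i=1}^{n} R(-\psi_{i})
    \prod_{\{h,h'\} \in E(\Gamma)} \Delta(-\psi_{h},-\psi_{h'})
    \bigotimes_{v} \Omega_{v} \Big). \]
\end{theorem}

This is Givental's action \cite{Giv} in the form given in
\cite[\S 2]{PPZ}, written for vectors rather than multilinear forms. The
Euler classes are nilpotent on $\Mb$, so we will prove the formula on
$p_{!}p^{*}\Mb$ and then pull it back. For this we need:

\begin{lemma}\label{lem:geomgysin}
  Under the equivalence $p_{!}\Mh \simeq \Mb$, the map $\gamma_{\Gamma}$
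  corresponds to $\xi_{\Gamma,*}$.
\end{lemma}
\begin{proof}
  Put $r = |E(\Gamma)|$. For an \'etale map $Y \to \Mb(c)$ from a
  manifold, we can apply Construction~\ref{con:gysin} to the diagram
  $Y[-]$, using the pullback of the Thom class. By Lemma~\ref{lem:local}
  for $c$ and $A_{\Gamma}$, this gives maps
  $C^{*}(\xi_{\Gamma}^{-1}Y)[-2r] \to C^{*}(Y)$, natural in $Y$. Thus
  $\gamma_{\Gamma}$ is induced by a morphism
  $\xi_{\Gamma,*}\Bbbk[-2r] \to \Bbbk$ in the derived category of sheaves
  on the orbifold $\Mb(c)$. Since $\xi_{\Gamma}$ is a finite immersion of
  complex codimension $r$, we have
  $\xi_{\Gamma}^{!}\Bbbk \simeq \Bbbk[-2r]$. Such morphisms are therefore
  classified by $H^{0}(\Mb(A_{\Gamma})) = \Bbbk$, with $1$ corresponding
  to the usual Gysin map.

  We compute the scalar on a polydisc $U = D^{r} \times D^{q}$ centred at
  a curve with dual graph $\Gamma$, using cohomology with supports in
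  $0 \times D^{q}$. By the proof of Lemma~\ref{lem:local}, the homotopy
  colimit has a factor
  $\widetilde{D} \cup_{S^{1}} \mathrm{Cone}(S^{1})$ for each edge. For
  each sheet of $\xi_{\Gamma}^{-1}U$, the corresponding component of
  $t_{\Gamma}$ collapses $\widetilde{D}$ in every factor. This is the
  Pontryagin--Thom collapse for $0 \times D^{q} \subseteq U$, so the
  scalar is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:giv}]
  Let $Q := p_{!}p^{*}\Mb$, with counit $\epsilon \colon Q \to \Mb$.
  Applying $p_{!}$ to $\Mh \to p^{*}\Mb$ gives a section
  $j \colon \Mb \to Q$ of $\epsilon$, with $j^{*}x_{h} = -\psi_{h}$. Let
  $\widetilde{\Omega}$ be the $Q$-theory adjoint to
  $R \circ p^{*}\Omega$. By naturality of the adjunction we have
  $R \cdot \Omega = j^{*}\widetilde{\Omega}$. Define classes on
  $Q(A_{\Gamma})$ by
  \[ \alpha_{\Gamma} := \prod_{i} R(x_{i})
    \prod_{\{h,h'\} \in E(\Gamma)} \Delta(x_{h},x_{h'})\;
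    \epsilon^{*}\bigotimes_{v} \Omega_{v}. \]
  By Lemma~\ref{lem:geomgysin} and the naturality of $\gamma_{\Gamma}$,
  it suffices to show that
  \[ \widetilde{\Omega}_{g,n} =
    \sum_{\Gamma} |\Aut \Gamma|^{-1}\gamma_{\Gamma}(\alpha_{\Gamma}). \]
  By Proposition~\ref{propn:gysin}(ii), we can check this after
  restricting to each $G$. Since $\widetilde{\Omega}$ is a theory, the
  left-hand side restricts to
  \[ \prod_{i} R(x_{i}) \prod_{e = \{h,h'\} \in E(G)}
    b_{e} \circ (R(x_{h}) \otimes R(x_{h'})) \bigotimes_{v} \Omega_{v}. \]
  The weighted sum over $\Gamma$ and $m \colon G \to \Gamma$ is a sum
  over subsets $S \subseteq E(G)$. So by Proposition~\ref{propn:gysin}(i)
  and \eqref{eq:glue}, the right-hand side restricts to
  \[ \prod_{i} R(x_{i}) \sum_{S \subseteq E(G)}\;
    \prod_{\{h,h'\} \in S} (x_{h}+x_{h'})\Delta(x_{h},x_{h'})
    \prod_{e \notin S} b_{e} \bigotimes_{v} \Omega_{v}. \]
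  These agree, because
  $b \circ (R(x) \otimes R(x')) = b + (x+x')\Delta(x,x')$.
\end{proof}

\subsection{Theories with positive boundary}\label{subsec:pos}
A $\Surf$-theory consists of operations without inputs, and these are
exactly the ones missing from the theories of \cite{Cos07,KS}. In this
section we construct them by removing discs from a surface and inserting a
unit. The point is that the choice of discs is contractible.

\begin{defn}
  Consider cobordisms between finite families of $\TT$-torsors where each
  component is either a stable surface with at least one incoming circle,
  or an annulus of length zero. By the latter we mean an isomorphism from
  an incoming to an outgoing circle, or an anti-isomorphism between two
  incoming circles. Chains of composable bundles of such cobordisms over
  $\Delta^{k}$ form a Segal object in groupoids. Realizing in $k$
  preserves the Segal condition, as in Lemma~\ref{lem:realize}, and gives
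  a symmetric monoidal \icat{} $\Bord$. It has two symmetric monoidal
  subcategories that we need:
  \begin{itemize}
  \item The annuli of length zero form $\bB_{X}$.
  \item The cobordisms whose components have genus zero and exactly one
    outgoing circle form a subcategory $\bD$.
  \end{itemize}
\end{defn}

\begin{remark}
  The moduli space of annuli is equivalent to $\TT$, and topological,
  smooth and conformal surfaces have equivalent moduli spaces. So $\Bord$
  is a model for the subcategory of the usual positive boundary cobordism
  \icat{} where no component is a disc. Likewise, $\bD$ is the \icat{} of
  finite unions of oriented discs and embeddings that are surjective on
  components; an embedding corresponds to the complement of its image.
  Symmetric monoidal functors out of $\bD$ are non-unital framed
  $E_{2}$-algebras.
\end{remark}

\begin{defn}
  Let $Z \colon \Bord \to \cC$ be a symmetric monoidal functor. Its
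  restriction to $\bB_{X}$ is a point $(V,b)$ of $\Pair_{X}(\cC)$; we
  also write $V$ for the value at the standard circle. We say $Z$ is
  \emph{unital} if the pair-of-pants product
  $\mu \colon V \otimes V \to V$ has a unit in the homotopy category of
  $\cC$.
\end{defn}

\begin{theorem}\label{thm:pos}
  A unital functor $Z$ determines a canonical theory
  $\theta_{Z} \in \Th(\Surf;V,b)$. For $k \geq 1$ and $(g,k+l)$ stable,
  the composite
  \[ \Mfr_{g,k+l} \xrightarrow{\theta_{Z}} \Map(\one,V^{\otimes (k+l)})
    \xrightarrow{b} \Map(V^{\otimes k},V^{\otimes l}) \]
  is homotopic to the map given by $Z$.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{lem:unit}
  If $Z$ is unital, its unit lifts canonically to a monoidal natural
  transformation $u$ from the constant functor $\one$ to $Z|_{\bD}$.
\end{lemma}
\begin{proof}
  By \cite[Theorem 5.4.4.5]{HA}, unital $E_{2}$-algebras are equivalent
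  to non-unital $E_{2}$-algebras that have a homotopy unit, with the maps
  that preserve it. Since $\one$ is the initial unital algebra, the space
  of non-unital $E_{2}$-maps $\one \to V$ that preserve the homotopy unit
  is contractible. Framed algebras are the homotopy fixed points for the
  action of $SO(2)$ on $E_{2}$-algebras, so the corresponding space of
  framed maps is contractible too.
\end{proof}

\begin{lemma}\label{lem:ran}
  For a surface $\Sigma$ and $D \in \bD$, let $\Emb(D,\Sigma)$ be the
  space of oriented embeddings of $D$ in the interior of $\Sigma$ that
  meet every component. Then $\colim_{D \in \bD^{\op}} \Emb(D,\Sigma)$ is
  contractible.
\end{lemma}
\begin{proof}
  Replace $\Sigma$ by its interior. Let $\cU$ be the poset of open
  subsets that are finite disjoint unions of open discs and meet every
  component of $\Sigma$, ordered by the inclusions that are surjective on
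  components. Suppose a finite set $s$ meets every component of $\Sigma$.
  Those $U \in \cU$ that contain $s$, and all of whose components meet
  $s$, form a cofiltered poset, as we see by taking small discs around
  $s$. We can therefore apply the Seifert--van Kampen theorem
  \cite[Theorem A.3.1]{HA} to configuration spaces and Ran spaces. Since
  $\Emb(D,-)$ is naturally equivalent to a bundle of frames over a
  configuration space, we get
  \[ \colim_{U \in \cU} \Emb(D,U) \simeq \Emb(D,\Sigma), \qquad
    \colim_{U \in \cU} \Ran(U) \simeq \Ran(\Sigma). \]
  Here $\Ran$ is the space of finite subsets that meet every component.
  It is a product of Ran spaces of connected manifolds, which are weakly
  contractible \cite[Theorem 5.5.1.6]{HA}. The second equivalence
  therefore shows that $\cU$ is weakly contractible. On the other hand,
  $\Emb(-,U)$ is a representable presheaf on $\bD$, so its colimit is a
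  point. By the first equivalence, the colimit we want is then the
  classifying space of $\cU$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
  Write $\cE := \cE(\Surf)$. The boundary functor
  $\partial \colon \cE \to \bB_{X}$ is a left fibration, since a surface
  can be glued uniquely along any labelled matching of its boundary
  circles. A theory on $(V,b)$ is the same thing as a monoidal natural
  transformation $\one \to Z \circ \partial$ of functors on $\cE$.

  For $D \in \bD$ and $S \in \bB_{X}$, let
  $F(D,S) \subseteq \Map_{\Bord}(\partial D,S)$ consist of the cobordisms
  that are stable after their incoming circles are capped off. This is a
  lax symmetric monoidal functor on $\bD^{\op} \times \bB_{X}$. Let $\bP$
  be the total \icat{} of the corresponding left fibration.

  We can also describe $\bP$ by pairs $D \subseteq \Sigma$. Consider the
  stack of chains
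  \[ D_{m} \subseteq \cdots \subseteq D_{0} \subseteq \Sigma_{0} \to
    \cdots \to \Sigma_{m}, \]
  where the arrows are gluings of stable surfaces, each $D_{i}$ is a
  union of discs, the complement of $D_{i+1}$ in $D_{i}$ lies in $\bD$,
  and that of $D_{0}$ in $\Sigma_{0}$ lies in $F$. Such a chain is a
  chain of cobordisms together with a choice of discs filling the
  innermost circles. By the Alexander trick, the group of homeomorphisms
  of a disc that rotate its boundary is equivalent to $\TT$. As
  realization preserves the relevant pullbacks, the homotopy types of
  these stacks form the nerve of $\bP$. Forgetting the discs therefore
  gives a symmetric monoidal functor $q \colon \bP \to \cE$ over
  $\bB_{X}$.

  On fibres, $q$ induces a map
  \[ \colim_{D \in \bD^{\op}} F(D,S) \to \cE_{S} \]
  of lax symmetric monoidal functors of $S$. By isotopy extension, its
  fibre over $\Sigma$ is the colimit in Lemma~\ref{lem:ran}, so it is an
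  equivalence. Mapping into $\Map(\one,Z(S))$, we conclude that
  restriction along $q$ is an equivalence on spaces of monoidal
  transformations $\one \to Z \circ \partial$. On $\bP$ we have such a
  transformation, namely
  \[ \one \xrightarrow{u} Z(\partial D)
    \xrightarrow{Z(\Sigma \setminus D)} Z(\partial \Sigma), \]
  with $u$ as in Lemma~\ref{lem:unit}. We let $\theta_{Z}$ be the unique
  theory that restricts to it.

  The universal family over $\Mfr_{g,k+l}$ has a trivialized collar on
  its first boundary circle. We can compute $\theta_{Z}$ on this family
  by taking $D$ to be a fixed disc in that collar. Composing
  $\Sigma \setminus D$ with $k$ annuli that have two inputs gives the
  cobordism $\Sigma$ with $k$ inputs, precomposed with a pair of pants at
  the first of them. The composite in the statement is therefore
  $\Sigma \mapsto Z(\Sigma) \circ (\mu(u,-) \otimes \mathrm{id})$, and
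  $\mu(u,-)$ is homotopic to the identity.
\end{proof}

Combining this with Corollary~\ref{cor:th}, we get:
\begin{cor}\label{cor:pos}
  A unital functor $Z \colon \Bord \to \cC$ and an equivalence
  $p^{*}(W,b_{0}) \simeq (V,b)$ in $\Pair_{X}(\cC)$ determine a theory in
  $\Th(\Mb;W,b_{0})$. It is the unique one whose restriction to $\Surf$
  corresponds to $\theta_{Z}$. \qed
\end{cor}

\subsection{Calabi--Yau algebras}
As our final application, we construct cohomological field theories from
Calabi--Yau algebras. Let $\mathcal{A}$ be a finite-dimensional unital
$\mathbb{Z}/2$-graded $A_{\infty}$-algebra over $\Bbbk$, with a
non-degenerate cyclic pairing of parity $d$. Let $V$ be its Hochschild
complex shifted by $d$, and let $W := HH_{*}(\mathcal{A})[d]$ be the
homology of $V$. We use three known results:
\begin{enumerate}[(H1)]
\item Up to quasi-isomorphism, $V$ is an algebra for the PROP of chains
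  on the moduli spaces of surfaces with parametrized boundary in which
  every component has an incoming circle. The circle acts by the Connes
  operator, and the annulus with two inputs induces the Mukai pairing
  $b_{0}$ on $W$. This is due to Costello \cite{Cos07} and
  Kontsevich--Soibelman \cite{KS}; see also \cite{WW}, and \cite{CCT} for
  the shifted $\mathbb{Z}/2$-graded form.
\item If $\mathcal{A}$ is smooth, then $b_{0}$ is non-degenerate
  \cite{Shk}.
\item If $\mathcal{A}$ is smooth and $\mathbb{Z}$-graded, then
  $HC^{-}_{*}(\mathcal{A}) \to HH_{*}(\mathcal{A})$ is surjective
  \cite{Kal}.
\end{enumerate}
By (H1) we have a symmetric monoidal functor from the positive boundary
cobordism \icat{} to $\Mod_{\Lambda}$. We write $Z$ for its restriction to
$\Bord$, and $(V,b)$ for the further restriction to $\bB_{X}$.

\begin{defn}
  A \emph{splitting} is an even linear section $s$ of the map
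  $\pi_{*}V^{h\TT} = HC^{-}_{*}(\mathcal{A})[d] \to W$. Equivalently, it
  is a homotopy class of equivalences $p^{*}W \simeq V$ of functors on
  $X$ that induce the identity on homology. Since $\Bbbk$ has
  characteristic zero, a pairing on $p^{*}W$ is determined up to homotopy
  by a $C_{2}$-invariant even series in $x$ of bilinear forms on $W$. We
  say $s$ is \emph{compatible} if the series $s^{*}b$ is the constant
  $b_{0}$.
\end{defn}

\begin{theorem}\label{thm:cy}
  Suppose $\mathcal{A}$ is smooth.
  \begin{enumerate}[(i)]
  \item Every compatible splitting $s$ determines a cohomological field
    theory
    \[ \Omega^{s}_{g,n} \in H^{*}(\Mb_{g,n}) \otimes W^{\otimes n},
      \qquad 2g-2+n>0, \]
    for the Mukai pairing, which lifts to a point of $\Th(\Mb;W,b_{0})$.
  \item For $k \geq 1$, pulling $\Omega^{s}_{g,k+l}$ back to
    $\Mfr_{g,k+l}$ and contracting $k$ factors with $b_{0}$ recovers the
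    operations
    $H_{*}(\Mfr_{g,k+l}) \otimes W^{\otimes k} \to W^{\otimes l}$ of
    (H1).
  \item If $s$ and $s'$ are compatible splittings, then $\Omega^{s'}$ is
    obtained from $\Omega^{s}$ by the formula of Theorem~\ref{thm:giv},
    with $R = (s')^{-1}s$.
  \item A compatible splitting exists whenever a splitting does, and in
    particular whenever $\mathcal{A}$ is $\mathbb{Z}$-graded.
  \end{enumerate}
\end{theorem}
\begin{proof}
  We first check that $Z$ is unital. The disc with one input gives an
  even map $\tau \colon W \to \Bbbk$ with $b_{0}(a,a') = \tau(aa')$,
  where the product is that of the pair of pants. By (H2) there is an
  even $u \in W$ with $b_{0}(u,-) = \tau$. Then
  \[ b_{0}(ua,a') = b_{0}(u,aa') = \tau(aa') = b_{0}(a,a') \]
  for all $a$ and $a'$, so $ua = a$. The product is graded commutative,
  and maps in $\Mod_{\Lambda}$ are determined up to homotopy by their
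  effect on homology. Hence $u$ is a homotopy unit.

  A compatible splitting $s$ lifts to an equivalence
  $p^{*}(W,b_{0}) \simeq (V,b)$, by choosing a homotopy between $s^{*}b$
  and $b_{0}$. Corollary~\ref{cor:pos} then gives a point of
  $\Th(\Mb;W,b_{0})$. Lifts of $s$ and $s'$ differ by an automorphism of
  $p^{*}(W,b_{0})$ with underlying series $(s')^{-1}s$, so
  Theorem~\ref{thm:giv} relates the resulting classes. For $s = s'$ this
  shows that the classes do not depend on the lift, which proves (i). In
  general it proves (iii). Part (ii) follows from Theorem~\ref{thm:pos},
  since $s$ induces the identity on $W$.

  For (iv), let $s$ be any splitting. By (H2) we can write
  $s^{*}b = b_{0}(T(x)-,-)$, where $T(0) = 1$. Invariance under $C_{2}$
  says that $T(-x)^{\dagger} = T(x)$, where $\dagger$ is the adjoint for
  $b_{0}$. The binomial series $R := T^{-1/2}$ satisfies the same
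  identity, so
  \[ (sR)^{*}b = b_{0}\big(R(-x)^{\dagger}T(x)R(x)-,-\big) = b_{0}. \]
  Thus $sR$ is compatible. In the $\mathbb{Z}$-graded case a splitting
  exists by (H3).
\end{proof}

\end{document}
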